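\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[in]{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{itheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\val}{val}
\newcommand{\kk}{\Bbbk}
\newcommand{\calP}{\mathcal{P}}

\begin{document}

\title[Matrix monoids inside operads]{Matrix monoids inside operads, Zariski closures,\\ and polynomial invariants of recursive programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm for the Zariski closure of the set generated by finitely many vectors under finitely many multilinear operations over a number field. The proof passes from an operad to a monoid of matrices, and shows that, up to one finite pattern in that monoid, only trees of bounded depth matter. It follows that one can compute the Zariski closure of a context-free set of matrices, and hence all polynomial invariants of an affine program with recursive procedures. We also use the algorithm to decide whether a weighted tree automaton over a number field is equivalent to a deterministic one, or to an unambiguous one.
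\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A multilinear operation becomes a linear operator once all of its arguments but one are frozen, and such operators can be multiplied. For a nonsymmetric operad $\calP$, this amounts to the associative product
\[
\alpha\cdot\beta=\alpha\circ_1\beta .
\]
Dotsenko \cite{Do} studied the resulting functor $\mathsf{A}$ from operads to associative algebras, together with its left adjoint $\mathcal{U}_{\max}$. The idea behind his results is that a tree can be cut into paths, or \emph{spines}, each of which is treated as one element of an associative algebra. In this way he transferred statements of Koszul duality theory from algebras to operads.

\smallskip

In this paper, we make the same transfer with Zariski closures in place of linear spans. Let $\Sigma$ be a finite set of multilinear operations on a finite-dimensional vector space $V$, with vectors regarded as operations of arity zero. Let $X\subset V$ be the set of values of all trees built from $\Sigma$. We wish to find all polynomials vanishing on $X$.

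When all arities are at most one, this is a question about a finitely generated monoid of matrices. It was answered by Derksen, Jeandel and Koiran \cite{DJK} for invertible matrices, and by Hrushovski, Ouaknine, Pouly and Worrell \cite{HOPW} in general. For larger arities, the spines still form a monoid of matrices $M$, but its generators are now indexed by the unknown set $X$. Closing up one layer of spines after another gives an increasing chain of closed sets, and the Noetherian property says nothing about such chains. The following result removes this difficulty. Here $f^*=\{1,f,f^2,\ldots\}$.

\begin{itheorem}[{Theorems \ref{th:density} and \ref{th:algorithm}}]
Let $\Sigma$ be a finite set of multilinear operations on a finite-dimensional vector space $V$ over a field of characteristic zero.
\begin{itemize}
\item[(i)] There are $f_1,\ldots,f_s\in M$, and an integer $N$ depending only on $\dim V$, such that the values of trees of depth less than $N$, with an operator from $f_1^*\cdots f_s^*$ inserted on each edge, form a Zariski dense subset of $X$.
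\item[(ii)] Over a number field, equations for the Zariski closure of $X$ can be computed from $\Sigma$.
\end{itemize}
\end{itheorem}

Multilinearity cannot simply be dropped: for polynomial operations, even of arity one, the closure is not computable \cite{HOPW}. Our argument gives no bound on the running time, and we do not treat fields of positive characteristic.

\smallskip

The main application is to a problem in the theory of program invariants. Karr \cite{Karr} showed how to find the affine relations between the variables of an affine program. M\"uller-Olm and Seidl \cite{MOS} allowed recursive procedures, and computed the polynomial relations of any degree fixed in advance. The theorem of \cite{HOPW} gives the relations of all degrees, but only without recursion. With recursion, one needs the Zariski closure of the image of a context-free language in a monoid of matrices. Ait El Manssour, Naraghi, Shirmohammadi and Worrell \cite{ANSW} state the computability of this closure as an open problem. They solve it for one-counter languages, and prove that the answer is negative for indexed languages; theirs is the closest earlier work known to us. We solve the problem for all context-free languages, and more generally for all multiple context-free languages (Theorem \ref{th:CFL}). Consequently, all polynomial invariants of a recursive affine program can be computed (Theorem \ref{th:programs}).

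\smallskip

A second application concerns weighted automata. Bell and Smertnig \cite{BS1,BS2} proved Reutenauer's conjecture that a rational series on words is unambiguous if its nonzero coefficients lie in a finitely generated multiplicative group. They also showed that one can decide whether a weighted word automaton over a field such as $\mathbb{Q}$ is equivalent to a deterministic or to an unambiguous one. We obtain the corresponding statements for trees in characteristic zero (Theorems \ref{th:det} and \ref{th:unamb}); to our knowledge, these are new as well. The deduction from the main theorem follows the method of Bell and Smertnig.

\smallskip

Several ingredients of the proof have a history. The study of a matrix semigroup through ranks, exterior powers and associated linear groups is classical \cite{Ok}, and is the basis of \cite{HOPW}. Factors of constant rank in long products appear in the iteration lemmas of Jacob \cite{Ja} and Reutenauer \cite{Re}, and in the factorisation forests of \cite{ANSW}. Approximating a context-free system by successive linear ones is the principle of Newtonian program analysis \cite{EKL}. We add two observations. First, a single finite pattern suffices to shorten all long products in $M$, even though $M$ need not be finitely generated (Proposition \ref{prop:long}). Second, this shortening can be applied along \emph{any} spine of a tree, so that an induction on the number of vertices bounds all spines at once.

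\section{Background, conventions, and standard results}\label{sec:background}

Throughout, $\kk$ is a field of characteristic zero, and $V$ is a vector space over $\kk$ of finite dimension $n$. We refer to \cite{Bo} for algebraic groups and to \cite{BW} for effective commutative algebra.

\subsection{Trees and their values}

A \emph{multilinear system} on $V$ is a finite set $\Sigma$ of multilinear maps $\omega\colon V^p\to V$, where the arity $p\ge0$ depends on $\omega$. Operations of arity zero are vectors. We call them \emph{constants}, and assume that there is at least one.

A \emph{tree} is a finite planar rooted tree in which each vertex with $p$ children is labelled by an operation of arity $p$. Its \emph{value} is defined by
\[
\val(\omega(t_1,\ldots,t_p))=\omega(\val(t_1),\ldots,\val(t_p)).
\]
The set $X$ of all values is the smallest subset of $V$ stable under all operations, including the constants. The \emph{depth} of a tree is the largest number of edges on a path from the root to a leaf. There are finitely many trees of each depth.

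\subsection{Zariski closures}\label{sec:closures}

Zariski closures, denoted by a bar, are taken over an algebraic closure of $\kk$. For a polynomial map $F$, we have
\[
F(\overline{A_1}\times\cdots\times\overline{A_p})\subset\overline{F(A_1\times\cdots\times A_p)} ,
\]
and the right hand side is irreducible if all $\overline{A_i}$ are. A set meets each irreducible component of its closure in a dense subset. The closure of a set of $\kk$-points is defined over $\kk$, and its formation commutes with extensions of $\kk$.

We need three facts about linear groups.
\begin{itemize}
\item[(G1)] A nonempty closed subsemigroup $S$ of $\GL_r$ is a subgroup. Indeed, for $g\in S$, the chain of closed sets $S\supset gS\supset g^2S\supset\cdots$ stabilises, so $gS=S$.
\item[(G2)] If $H$ is a closed normal subgroup of a linear algebraic group, and both groups are defined over $\kk$, then $H$ is the kernel of a representation defined over $\kk$ \cite[Th.~5.6]{Bo}.
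\item[(G3)] If $\kk$ is a finitely generated field, then a subgroup of $\GL_r(\kk)$ in which all elements have finite order is finite.
\end{itemize}
The last fact is a form of Schur's theorem. The eigenvalues of the elements are roots of unity of degree at most $r$ over $\kk$, and there are finitely many of those. The group therefore has finite exponent, and it is finite by Burnside's theorem \cite[\S36]{CR}.

\subsection{Computing with closed sets}\label{sec:effective}

In algorithmic statements, $\kk$ is a number field and closed sets are given by equations. Unions, intersections, closures of images under polynomial maps, dimensions, irreducible components and radical ideals are computable, and inclusions are decidable \cite{BW}.

The closure of the group generated by an invertible matrix is computable \cite{DJK}. It follows that $\overline{f^*}$ is computable for every $f\in\End(V)$, where $f^*=\{f^k\colon k\ge0\}$. To see this, write $f=f_0\oplus f_1$ with $f_0$ nilpotent and $f_1$ invertible. Then $f^k=0\oplus f_1^k$ for $k\ge n$. By (G1), the matrices $f_1^k$ with $k\ge n$ have the same closure as the group generated by $f_1$.

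\subsection{Weighted tree automata}\label{sec:wta}

A \emph{weighted tree automaton} \cite{BR} has a finite set of states $Q$, and a finite set of symbols $\omega$ with prescribed arities. It assigns a weight in $\kk$ to each \emph{transition} $\omega(q_1,\ldots,q_p)\to q$, and a \emph{final weight} to each state. A \emph{run} on a tree assigns a state to each vertex. Its weight is the product of the weights of its transitions and the final weight of the state at the root. The \emph{series} $F$ of the automaton sends a tree to the sum of the weights of its runs.

Equivalently, the symbols act as a multilinear system on $V=\kk^Q$, the final weights form a linear form $\lambda$, and $F(t)=\lambda(\val(t))$. Two automata are \emph{equivalent} if they have the same series. An automaton is \emph{deterministic} if, given $\omega,q_1,\ldots,q_p$, at most one $q$ gives a transition of nonzero weight. It is \emph{unambiguous} if each tree has at most one run of nonzero weight.

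In Section \ref{sec:automata}, we use the theorem on unit equations \cite[Th.~1.1]{ESS} in the following form. Let $G\subset\kk^\times$ be a finitely generated group, and let $a_1,\ldots,a_s\in\kk^\times$. Up to a common factor, the equation $a_1y_1+\cdots+a_sy_s=0$ has finitely many solutions in $G^s$ for which no nonempty proper subsum vanishes.

\section{The monoid of spines and its patterns}

In this section, we attach a monoid of matrices to a multilinear system, and prove the results on monoids that will later be transferred to trees.

\begin{definition}
An \emph{elementary operator} of a multilinear system $\Sigma$ is an operator
\[
x\mapsto\omega(x_1,\ldots,x_{i-1},x,x_{i+1},\ldots,x_p),\qquad \omega\in\Sigma,\quad x_j\in X .
\]
The \emph{monoid of spines} $M\subset\End(V)$ is the monoid generated by the elementary operators.
\end{definition}

Clearly $MX\subset X$. The elements of $M$ are the operators defined by \emph{contexts}, that is, by trees in which one leaf is replaced by a variable.

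To compare with \cite{Do}, let $\calP$ be the nonsymmetric operad in sets generated by the operations of $\Sigma$ with their arguments permuted in all possible ways. Then $M$ consists of the operators $\alpha(-,x_2,\ldots,x_k)$ with $\alpha\in\calP(k)$ and $x_j\in X$, and its product is induced by the product $\circ_1$ of $\mathsf{A}(\calP)$. The permutations are there because we shall need every spine of a tree, and not only the leftmost one.

\begin{definition}
Let $M$ be any submonoid of $\End(V)$.
\begin{enumerate}
\item A \emph{pattern} in $M$ is a subset of the form $f_1^*\cdots f_s^*$, with $f_1,\ldots,f_s\in M$.
\item For $u,v\in M$ of the same rank $r$, we write $u\to v$ if $\rk(uwv)=r$ for some $w\in M$.
\end{enumerate}
\end{definition}

Every pattern contains $1$. Hence a product of patterns is a pattern containing each of its factors.

For a fixed $r\ge1$, we write $\widehat m=\Lambda^r(m)$. The map $m\mapsto\widehat m$ is multiplicative, and $\widehat m\ne0$ if and only if $\rk m\ge r$. If $\rk v=r$, then $\widehat v$ has rank one, and so
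\begin{equation}\label{eq:glue}
\rk(av)=\rk(vb)=r\quad\Longrightarrow\quad\rk(avb)=r .
\end{equation}
In particular, the relation $\to$ is transitive.

We start with invertible matrices. Part of the next proof is the usual argument showing that connected subgroups generate a closed subgroup.

\begin{proposition}\label{prop:group}
Let $\kk$ be finitely generated, and let $G$ be a nonempty subsemigroup of $\GL_r(\kk)$. Then the closure $\overline G$ of $G$ in $\GL_r$ is a group, and there are $h_1,\ldots,h_s\in G$ such that $h_1^*\cdots h_s^*$ is dense in $\overline G$.
\end{proposition}

\begin{proof}
In this proof, closures are taken in $\GL_r$. By (G1), $\overline G$ is a group, so it is also the closure of the group $\Gamma$ generated by $G$.

Call a closed set \emph{good} if it is the closure of $h_1^*\cdots h_s^*$ for some $h_i\in G$. Good sets contain $1$ and lie in $\overline G$, and a product of good sets is contained in a good set. By (G1), we have $h^{-1}\in\overline{h^*}$, so every element of $\Gamma$ lies in a good set.

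Among the irreducible components of all good sets, choose one, $Y$, of the largest dimension. The set $Y\cap\Gamma$ is dense in $Y$. Take $y$ in it, and put $H=y^{-1}Y$. Then $H$ is closed and irreducible, contains $1$, and lies in a good set. Also, $H\cap\Gamma$ is dense in $H$, so $H$ is defined over $\kk$.

Let $Y'$ be any irreducible set that contains $1$ and lies in a good set. Then $\overline{HY'}$ is irreducible, contains $H$, and lies in a good set. By the choice of $Y$, it equals $H$. We apply this three times.
\begin{itemize}
\item For $Y'=H$, it shows together with (G1) that $H$ is a group.
\item For $Y'=gHg^{-1}$ with $g\in\Gamma$, it shows that $H$ is normalised by $\Gamma$, and hence by $\overline G$.
\item For $Y'$ the identity component of $\overline{h^*}$ with $h\in G$, it shows that a positive power of $h$ lies in $H$.
\end{itemize}

By (G2), there is a representation $\rho$ of $\overline G$, defined over $\kk$, with kernel $H$. The semigroup $\rho(G)$ consists of matrices of finite order with entries in $\kk$. It is therefore a group, and is finite by (G3). Thus $\overline G$ is a finite union of cosets $gH$ with $g\in G$. Each coset lies in a good set. The closure of the product of these finitely many good sets is good and contains all the cosets, so it equals $\overline G$.
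\end{proof}

Next, we show that the middle of a suitable product can be replaced by a pattern which does not depend on the product.

\begin{proposition}\label{prop:replace}
Let $\kk$ be finitely generated, and let $M$ be any submonoid of $\End(V)$. There is a pattern $Z$ in $M$ such that
\[
uwv\in\overline{uZv}
\]
for all $u,v,w\in M$ satisfying $\rk u=\rk v=\rk(uwv)$ and $v\to u$.
\end{proposition}

\begin{proof}
There is nothing to prove for rank zero. It is enough to find a pattern for each rank $r\ge1$, since we may then multiply these patterns.

Fix $r$. Choose a finite set $S\subset M$ such that the operators $\widehat a$ with $a\in S$ span the same space as all $\widehat m$ with $m\in M$. Likewise, choose a finite set $S'$ of elements of $M$ of rank $r$ such that the operators $\widehat e$ with $e\in S'$ span the same space as all $\widehat m$ with $m\in M$ of rank $r$. By linearity, whenever $x\to y$ holds for elements of rank $r$, there is $a\in S$ with $\rk(xay)=r$.

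For $e\in S'$ with $e\to e$, put $E=\im e$ and
\[
G_e=\{(em)|_E\colon m\in M,\ \rk(eme)=r\}.
\]
This is the set of invertible operators on $E$ of the form $(em)|_E$, so it is a nonempty subsemigroup of $\GL(E)$. By Proposition \ref{prop:group}, there is a pattern
\[
Z_e=(em_1)^*\cdots(em_s)^*
\]
in $M$ whose restriction to $E$ is dense in the group $\overline{G_e}$. Let $Z$ be the product, in any order, of the finitely many patterns $a^*Z_e\,e^*b^*$, over all such $e$ and all $a,b\in S$. It contains each set $aZ_e\,eb$.

Now let $u,v,w$ be as in the statement, with common rank $r$, and choose $w'\in M$ with $\rk(vw'u)=r$. Applying \eqref{eq:glue} twice, we see that $uw(vw'u)wv$ has rank $r$. The operator $\Lambda^r(vw'u)$ is a linear combination of the $\widehat e$ with $e\in S'$. Hence $\rk(uwewv)=r$ for some $e\in S'$, and so $u\to e\to v$. Since $v\to u$, transitivity also gives $e\to u$, $v\to e$ and $e\to e$. We may therefore choose $a,b\in S$ and $a',b'\in M$ with
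\[
\rk(uae)=\rk(ebv)=\rk(ea'u)=\rk(vb'e)=r .
\]

The map $(ua)|_E$ is an isomorphism from $E$ onto $\im u$, and $ebv$ maps $V$ onto $E$ with kernel $\ker v$. The operator $uwv$ has image $\im u$ and kernel $\ker v$. Consequently,
\begin{equation}\label{eq:gamma}
uwv=(ua)|_E\circ\gamma\circ ebv
\end{equation}
for some $\gamma\in\GL(E)$. Multiplying by $ea'$ on the left and by $b'$ on the right, and restricting to $E$, we get
\[
(ea'uwvb')|_E=(ea'ua)|_E\circ\gamma\circ(ebvb')|_E .
\]
By \eqref{eq:glue}, the operators $ea'uae$ and $ebvb'e$ have rank $r$. So the two outer factors on the right belong to $G_e$. The left hand side is then invertible, and belongs to $G_e$ too. As $\overline{G_e}$ is a group, it contains $\gamma$.

Thus $\gamma$ lies in the closure of $Z_e|_E$. By \eqref{eq:gamma}, the operator $uwv$ lies in the closure of $uaZ_e\,ebv$, which is a subset of $uZv$.
\end{proof}

Finally, the situation of Proposition \ref{prop:replace} occurs in every long product. In the statement below, the $g_i$ will correspond to vertices of a tree and the $z_i$ to its edges.

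\begin{proposition}\label{prop:long}
There is an integer $N$, depending only on $n$, with the following property. Let $M$ and $Z$ be as in Proposition \ref{prop:replace}. For all $g_1,\ldots,g_N,z_1,\ldots,z_{N-1}\in M$, there are indices $i$ and $j\ge i+2$ such that
\[
g_1z_1g_2\cdots z_{N-1}g_N\in\overline{(g_1z_1\cdots z_{i-1}g_i)\,Z\,(g_jz_j\cdots z_{N-1}g_N)} .
\]
\end{proposition}

\begin{proof}
Put $D=2^n+1$. By Ramsey's theorem, there is $N$ such that each colouring of the two-element subsets of $\{1,\ldots,N\}$ with $n+1$ colours has a monochromatic subset of size $6D$.

For $i<j$, put $p(i,j)=g_iz_i\cdots z_{j-1}g_j$, and colour $\{i,j\}$ by the rank of $p(i,j)$. Let $i_1<\cdots<i_{6D}$ be a monochromatic subset, of colour $r$. Define
\[
u_k=p(i_{3k-2},i_{3k-1}),\qquad 1\le k\le 2D .
\]
For $k<l$, we have
\[
p(i_{3k-2},i_{3l-1})=u_kw_{kl}u_l ,
\]
where $w_{kl}$ is the product of all factors strictly between $g_{i_{3k-1}}$ and $g_{i_{3l-2}}$. The operators $u_k$, $u_l$ and $u_kw_{kl}u_l$ all have rank $r$.

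We claim that $u_l\to u_k$ for some $k<l$. This is clear if $r=0$. For $r\ge1$, suppose that it is false. Write the rank one operator $\widehat{u_k}$ as $\xi\mapsto\kappa_k(\xi)\iota_k$, where $\iota_k\in\Lambda^rV$ and $\kappa_k$ is a linear form on $\Lambda^rV$. Consider the $D\times D$ matrix with entries
\[
c_{ab}=\kappa_{2a-1}\bigl(\widehat{w}_{2b-1,2b}\,\iota_{2b}\bigr).
\]
We have $c_{ab}\ne0$ exactly when $u_{2a-1}w_{2b-1,2b}u_{2b}$ has rank $r$. This holds for $a=b$. By our assumption it fails for $a>b$, since then $2a-1>2b$. The matrix is thus triangular and invertible. This is impossible, because its rank is at most $\dim\Lambda^rV<D$.

Choose $k<l$ with $u_l\to u_k$. By Proposition \ref{prop:replace}, we have $u_kw_{kl}u_l\in\overline{u_kZu_l}$. Multiplying by the remaining factors on both sides gives the statement for $i=i_{3k-1}$ and $j=i_{3l-2}$. Since $i<i_{3k}<j$, we have $j\ge i+2$.
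\end{proof}

\section{Decorated trees and Zariski closures}

We now return from monoids to trees. As in the description of $\mathcal{U}_{\max}$ in \cite{Do}, we use trees in which a whole spine is recorded by a single label. Here the labels come from the monoid of spines $M$ of a multilinear system $\Sigma$.

\begin{definition}
Let $Z$ be a pattern in $M$. A \emph{$Z$-decorated tree} is a tree in which each edge joining two vertices carries an element of $Z$. Its value is computed as for an ordinary tree, except that the label of an edge is applied to the vector passing along that edge towards the root.
\end{definition}

The value of a decorated tree lies in $X$, since $MX\subset X$. Conversely, each element of $X$ is the value of a decorated tree with all edge labels equal to $1$. The depth and the vertices of a decorated tree are those of its underlying tree.

\begin{theorem}\label{th:density}
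Let $\Sigma$ be a multilinear system on $V$, and let $N$ be the integer of Proposition \ref{prop:long}. There is a pattern $Z$ in the monoid of spines such that the values of $Z$-decorated trees of depth less than $N$ form a Zariski dense subset of $X$.
\end{theorem}

\begin{proof}
In a basis of $V$, the operations of $\Sigma$ have finitely many structure constants. The subfield they generate contains all coordinates of the elements of $X$ and $M$. We may therefore assume that $\kk$ is finitely generated. Let $Z$ be given by Proposition \ref{prop:replace}, and let $Y$ be the closure of the set of values of $Z$-decorated trees of depth less than $N$.

We prove that the value of every $Z$-decorated tree $t$ lies in $Y$, by induction on the number of vertices of $t$. If the depth of $t$ is less than $N$, this holds by definition. Otherwise, choose a path of $N$ edges starting at the root, and number its vertices $1,\ldots,N+1$, so that the root is the vertex $1$.

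For $k\le N$, consider the operation at the vertex $k$. Freeze each of its inputs that is off the path at the vector arriving there. These vectors lie in $X$, so we obtain an elementary operator $g_k\in M$. Let $z_k$ be the label of the edge between the vertices $k$ and $k+1$, and let $y$ be the vector arriving at the vertex $N$ along the path. Then
\[
\val(t)=g_1z_1g_2\cdots z_{N-1}g_N\,y .
\]
By Proposition \ref{prop:long}, there are $i$ and $j\ge i+2$ such that $\val(t)$ lies in the closure of the set of vectors
\begin{equation}\label{eq:shorter}
(g_1z_1\cdots z_{i-1}g_i)\,z\,(g_jz_j\cdots z_{N-1}g_N)\,y,\qquad z\in Z .
\end{equation}

Delete from $t$ the vertices $i+1,\ldots,j-1$, together with the subtrees attached to them off the path. Join the vertex $j$ to the vacated input of the vertex $i$ by an edge labelled $z$. The result is a $Z$-decorated tree with value \eqref{eq:shorter}. It has fewer vertices than $t$, because $j\ge i+2$. By induction, all the vectors \eqref{eq:shorter} lie in $Y$. Since $Y$ is closed, it contains $\val(t)$.
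\end{proof}

The proof does not say how to find $Z$. That is no obstacle to an algorithm, because a correct answer can be recognised once it appears.

\begin{theorem}\label{th:algorithm}
There is an algorithm which, given a multilinear system $\Sigma$ over a number field, computes equations for $\overline X$.
\end{theorem}

\begin{proof}
By listing all contexts, we obtain an effective enumeration $f_1,f_2,\ldots$ of $M$, possibly with repetitions. Define closed subsets $Y_0=\varnothing$ and
\[
Y_{k+1}=\overline{\,Y_k\ \cup\ \bigcup_{\omega\in\Sigma}\omega(Y_k,\ldots,Y_k)\ \cup\ \bigcup_{i\le k}\overline{f_i^*}\,Y_k\,} ,
\]
where a constant $\omega$ contributes the point $\omega$. These sets are computable by Section \ref{sec:effective}. The algorithm computes them in turn, and stops at the first $Y_k$ which is stable under all operations of $\Sigma$, including the constants.

The set $\overline X$ is stable under $\Sigma$ and under $\overline M$, so $Y_k\subset\overline X$ for all $k$. A closed set stable under $\Sigma$ contains $\overline X$. Hence the output is correct whenever the algorithm stops.

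It remains to show that it stops. Let $Z=f_{i_1}^*\cdots f_{i_s}^*$ be the pattern of Theorem \ref{th:density}, and let $k_0\ge1$ be an upper bound for $i_1,\ldots,i_s$. For $k\ge k_0$, we have $ZY_k\subset Y_{k+s}$. By induction on $d$, the values of $Z$-decorated trees of depth at most $d$ lie in $Y_{k_0+d(s+1)}$. By Theorem \ref{th:density}, the set $Y_{k_0+N(s+1)}$ equals $\overline X$, which is stable under $\Sigma$.
\end{proof}

Theorem \ref{th:density} also gives, in characteristic zero, a multilinear version of the theorem of McNaughton and Zalcstein \cite{MZ} that finitely generated periodic semigroups of matrices are finite.

\begin{corollary}
Suppose that $X$ spans $V$. Then $X$ is finite if and only if $f^*$ is finite for every $f\in M$.
\end{corollary}

\begin{proof}
If all the sets $f^*$ are finite, then so is $Z$. Theorem \ref{th:density} then gives a finite dense subset of $X$, so $X$ is finite. Conversely, an element of $M$ is determined by the map $X\to X$ that it induces, so $M$ is finite if $X$ is.
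\end{proof}

\section{Polynomial invariants of grammars and programs}

In this section, $\kk$ is a number field. We first put Theorem \ref{th:algorithm} in a form that is easier to apply.

\subsection{Sorts and affine terms do not affect computability}

Suppose that we are given finitely many finite-dimensional spaces $U_q$, indexed by \emph{sorts} $q$, and finitely many \emph{rules}
\[
\omega\colon U_{q_1}\times\cdots\times U_{q_p}\to U_q,\qquad p\ge0 ,
\]
each of which is affine in every argument separately. Let $(X_q)$ be the smallest family of subsets $X_q\subset U_q$ stable under the rules.

\begin{proposition}\label{prop:sorted}
The closures $\overline{X_q}$ are computable.
\end{proposition}

\begin{proof}
If there is no rule of arity zero, all $X_q$ are empty. Otherwise, put $\widetilde U_q=\kk\oplus U_q$ and $V=\bigoplus_q\widetilde U_q$. Each rule $\omega$ determines a unique multilinear map $\widetilde\omega\colon\widetilde U_{q_1}\times\cdots\times\widetilde U_{q_p}\to\widetilde U_q$ with
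\[
\widetilde\omega((1,x_1),\ldots,(1,x_p))=(1,\omega(x_1,\ldots,x_p)).
\]
Extend it to $V$ by zero on all other summands. The nonzero values of the resulting multilinear system are exactly the vectors $(1,x)\in\widetilde U_q$ with $x\in X_q$. The point $0$ and the affine subspaces $\{1\}\times U_q$ are pairwise disjoint closed subsets of $V$. Hence the intersection of $\overline X$ with $\{1\}\times U_q$ is $\{1\}\times\overline{X_q}$, and Theorem \ref{th:algorithm} applies.
\end{proof}

A monoid is an operad concentrated in arity one, so the following statement contains the theorem of \cite{HOPW} on matrix monoids.

\begin{corollary}
Let $\calP$ be the nonsymmetric operad in sets generated by finitely many multilinear operations on $V$, possibly including constants. For each $k$, the closure of $\calP(k)$ in $\Hom(V^{\otimes k},V)$ is computable.
\end{corollary}

\begin{proof}
Take the spaces $U_j=\Hom(V^{\otimes j},V)$ for $0\le j\le\max(k,1)$. As rules, take the constant $\mathrm{id}\in U_1$ and the maps $(\alpha_1,\ldots,\alpha_p)\mapsto\omega\circ(\alpha_1\otimes\cdots\otimes\alpha_p)$, for each generator $\omega$ and each choice of arities of the $\alpha_i$ with sum at most $\max(k,1)$. These maps are multilinear, and $X_j=\calP(j)$.
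\end{proof}

\subsection{Context-free sets of matrices have computable closures}

Recall that in a \emph{multiple context-free grammar} \cite{SMFK}, each nonterminal $A$ generates tuples of words of a fixed length $m_A$, and the start symbol generates single words. A production takes one tuple for each nonterminal on its right hand side. It builds each word of a new tuple by concatenating letters and words of the given tuples, and each given word is used at most once in total. Context-free grammars are the basic case, in which all $m_A$ equal $1$.

\begin{theorem}\label{th:CFL}
There is an algorithm which, given a context-free or multiple context-free grammar for a language $L$, and a homomorphism $\varphi$ from the free monoid on its alphabet to $\Mat_d(\kk)$, computes equations for $\overline{\varphi(L)}$.
\end{theorem}

\begin{proof}
For a context-free grammar, take one sort for each nonterminal $A$, with $U_A=\Mat_d(\kk)$. A production $A\to w_0B_1w_1\cdots B_pw_p$ gives the multilinear rule
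\[
(x_1,\ldots,x_p)\mapsto\varphi(w_0)x_1\varphi(w_1)\cdots x_p\varphi(w_p).
\]
Then $X_A$ is the image under $\varphi$ of the language generated by $A$, and Proposition \ref{prop:sorted} applies.

For a multiple context-free grammar, let $R$ be the algebra $\kk\times\Mat_d(\kk)$, and let $\psi(w)=(1,\varphi(w))\in R$. Put $U_A=R^{\otimes m_A}$, and represent a tuple of words by the tensor product of their images under $\psi$.

Consider a production. The tensor representing its output is a tensor product of products in $R$. Each given word that is used contributes exactly one factor $\psi(w)$. For each given word that is not used, we multiply the result by the first coordinate of $\psi(w)$, which equals $1$. The resulting expression is linear in the image of every given word. It therefore defines a multilinear map of the spaces $U_A$, which we take as the rule for this production. For the start symbol, Proposition \ref{prop:sorted} computes $\overline{\psi(L)}=\{1\}\times\overline{\varphi(L)}$.
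\end{proof}

\subsection{Recursive affine programs have computable invariants}

An \emph{affine program with procedures} consists of finitely many finite directed graphs, the procedures, one of which is the main one. Each has an entry vertex and an exit vertex. Each edge is labelled either by an affine assignment to a common vector of $d$ variables, or by a call to a procedure. Calls may be recursive, and all branching is nondeterministic.

An execution starts at the entry of the main procedure, with a vector of values in a given closed set $I$. For instance, $I$ may be a point or the whole space. A \emph{polynomial invariant} at a vertex $\ell$ is a polynomial that vanishes on the variables whenever an execution is at $\ell$.

\begin{theorem}\label{th:programs}
Given an affine program with procedures over a number field, one can compute, for every vertex, generators of the ideal of all polynomial invariants at that vertex.
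\end{theorem}

\begin{proof}
Let $L_\ell$ be the set of sequences of assignments performed by executions from the start up to a visit to $\ell$. It is accepted by a pushdown automaton whose stack holds the return vertices of the pending calls. So a context-free grammar for $L_\ell$ can be constructed.

Represent a vector of values $x$ by the row $(1,x)$, and an assignment $a$ by the matrix $\varphi(a)$ of size $d+1$ that performs it by right multiplication. The rows reachable at $\ell$ form the set $(\{1\}\times I)\,\varphi(L_\ell)$. Its closure is the closure of $(\{1\}\times I)\,\overline{\varphi(L_\ell)}$. This is computable by Theorem \ref{th:CFL}, and its radical ideal is the ideal of invariants.
\end{proof}

\section{Zariski closures and weighted tree automata}\label{sec:automata}

In this section, we fix a weighted tree automaton, given by a multilinear system $\Sigma$ on $V$ and a linear form $\lambda$, with series $F$. Equivalent automata are sought over the same field $\kk$. The criterion in the first proof below is a form of the Myhill--Nerode theorem for tree series \cite{Bor}; the new point is that it can be checked.

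\begin{theorem}\label{th:det}
Over a number field, it is decidable whether a weighted tree automaton is equivalent to a deterministic one.
\end{theorem}

\begin{proof}
We first replace $V$ by the span of $X$. We then pass to the quotient by the subspace
\[
\{v\colon\lambda(mv)=0\text{ for all }m\in M\}.
\]
By multilinearity, this is the largest subspace of $\ker\lambda$ stable under all operators $\omega(v_1,\ldots,-,\ldots,v_p)$ with $v_i\in V$, so the operations descend to the quotient. Both steps are effective by linear algebra, and neither changes $F$.

After these steps, a linear combination $\sum c_t\val(t)$ vanishes if and only if $\sum c_tF(C[t])=0$ for all contexts $C$. Here $C[t]$ is the tree obtained by substituting $t$ for the variable. Consequently, for any equivalent automaton with value map $\val'$, the assignment $\val'(t)\mapsto\val(t)$ extends to a linear map on the span of the vectors $\val'(t)$.

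We claim that $F$ is the series of a deterministic automaton if and only if $X$ lies in finitely many lines through the origin. In a deterministic automaton, each value has at most one nonzero coordinate, so the linear map above proves necessity. Conversely, take as states the lines spanned by nonzero elements of $X$, and choose a nonzero $v_q\in X$ on each line $q$. The vector $\omega(v_{q_1},\ldots,v_{q_p})$ lies in $X$, so it is either zero or $cv_q$ for a unique state $q$ and a unique $c\ne0$. In the latter case, give the transition $\omega(q_1,\ldots,q_p)\to q$ the weight $c$. With final weights $\lambda(v_q)$, this is a deterministic automaton with series $F$.

To test the condition, add to $\Sigma$ the operation $x\mapsto2x$. The new set of values is $\{2^kx\colon k\ge0,\ x\in X\}$. Its closure is the smallest closed cone containing $X$, and is computable by Theorem \ref{th:algorithm}. The condition holds exactly when this cone has dimension at most one.
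\end{proof}

For unambiguous automata, we adapt the argument that Bell and Smertnig \cite{BS1,BS2} gave for words. The irreducible components of $\overline X$ play the role of their linear hull.

\begin{theorem}\label{th:unamb}
Over any field $\kk$ of characteristic zero, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $F$ is the series of an unambiguous automaton;
\item[(ii)] the nonzero values of $F$ lie in a finitely generated subgroup of $\kk^\times$.
\end{itemize}
Over a number field, it is decidable whether these conditions hold.
\end{theorem}

\begin{proof}
If (i) holds, each nonzero value of $F$ is a product of weights taken from a finite set, which gives (ii).

Let $Y_1,\ldots,Y_m$ be the irreducible components of $\overline X$. For an operation $\omega$ and indices $i_1,\ldots,i_p$, the set $\omega(Y_{i_1},\ldots,Y_{i_p})$ is an irreducible subset of $\overline X$. Choose a component $Y_j$ containing it, and write $j=\delta_\omega(i_1,\ldots,i_p)$. These choices assign to each tree $t$, recursively, an index $\delta(t)$ with $\val(t)\in Y_{\delta(t)}$.

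Put $X_i=\{\val(t)\colon\delta(t)=i\}$. This set contains all points of $X$ that lie on no component other than $Y_i$, so it is dense in $Y_i$. Let $W_i$ be its linear span. As $Y_i$ is irreducible, $X_i$ is not covered by finitely many proper subspaces of $W_i$. By multilinearity, $\omega(W_{i_1},\ldots,W_{i_p})\subset W_j$ for $j=\delta_\omega(i_1,\ldots,i_p)$.

Call a family of finite sets $\Psi_i$ of nonzero linear forms on $W_i$ \emph{complete} if the following conditions hold:
\begin{itemize}
\item[(a)] for each $i$, the form $\lambda|_{W_i}$ is zero or a multiple of an element of $\Psi_i$;
\item[(b)] if $j=\delta_\omega(i_1,\ldots,i_p)$ and $\psi\in\Psi_j$, then the multilinear form $\psi\circ\omega$ on $W_{i_1}\times\cdots\times W_{i_p}$ is zero or equals $c\,\psi_1\otimes\cdots\otimes\psi_p$ for some $c\in\kk$ and $\psi_k\in\Psi_{i_k}$.
\end{itemize}

Let us show that a complete family gives an unambiguous automaton. Its states are the pairs $(i,\psi)$ with $\psi\in\Psi_i$. For each nonzero form in (b), fix one decomposition, and include the transition
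\[
\omega((i_1,\psi_1),\ldots,(i_p,\psi_p))\to(j,\psi)
\]
with weight $c$. For each $i$ with $\lambda|_{W_i}\ne0$, fix one expression $\lambda|_{W_i}=c'\psi$, and give $(i,\psi)$ the final weight $c'$. All other weights are zero.

By induction on $t$, the runs on $t$ with the state $(i,\psi)$ at the root have total weight $\psi(\val(t))$ if $i=\delta(t)$, and zero otherwise, before the final weight is applied. So the series is $F$. In a run of nonzero weight, the indices are determined from the leaves to the root, and the forms are then determined from the root to the leaves. The automaton is therefore unambiguous.

Now assume (ii), with the group $G$. Let $\Phi_i$ be the set of nonzero forms $(\lambda\circ f)|_{W_i}$ with $f\in M$. On $X_i$, each of them takes values in $G\cup\{0\}$, since these are values of $F$.

We claim that pairwise nonproportional elements of $\Phi_i$ are linearly independent. Otherwise, take a relation $a_1\phi_1+\cdots+a_s\phi_s=0$ between such elements with the smallest number of terms. Then $s\ge3$, and each nonempty proper subsum is a nonzero form. If none of these subsums vanishes at $x\in X_i$, then $(\phi_1(x),\ldots,\phi_s(x))$ is a solution in $G^s$ of a unit equation, with no vanishing proper subsum. By the theorem recalled in Section \ref{sec:wta}, the ratio $\phi_1(x)/\phi_2(x)$ takes finitely many values at such $x$. So $X_i$ is covered by finitely many hyperplanes of $W_i$, a contradiction. Thus $\Phi_i$ lies in at most $\dim W_i$ lines.

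Let $\Psi_i$ consist of one element of $\Phi_i$ from each line that meets $\Phi_i$. Condition (a) is clear, and so is (b) for $p=0$. For $p\ge1$, suppose that $\beta=\psi\circ\omega$ is nonzero, and fix a position $k$. Substituting elements of the sets $X_{i_l}$ in all positions $l\ne k$ turns $\beta$ into zero or an element of $\Phi_{i_k}$. This substitution defines a polynomial map on the irreducible variety $\prod_{l\ne k}Y_{i_l}$, and it sends a dense subset into finitely many lines. Its image therefore lies in a single line, spanned by some $\psi_k\in\Psi_{i_k}$. Since this holds for every $k$, and each $X_{i_l}$ spans $W_{i_l}$, the form $\beta$ is a multiple of $\psi_1\otimes\cdots\otimes\psi_p$. The family is complete, which proves (i).

Finally, let $\kk$ be a number field. By Theorem \ref{th:algorithm}, we can compute the $Y_i$, the maps $\delta_\omega$, and the spaces $W_i$, which are the $\kk$-points of the linear spans of the $Y_i$. We build lists $\Psi_i$ of forms, taken up to scalars, starting from the nonzero forms $\lambda|_{W_i}$. For each listed $\psi$, we compute all the forms $\psi\circ\omega$ of (b). If a nonzero one is not a product of linear forms, we reject. Otherwise, we add the factors of the nonzero ones to the lists. We also reject as soon as some $\Psi_i$ has more than $\dim W_i$ elements, so the procedure terminates.

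If it does not reject, it produces a complete family, and (i) holds. Conversely, every listed form is proportional to an element of the corresponding $\Phi_i$. Indeed, a factor $\psi_k$ of a nonzero form $\psi\circ\omega$ is recovered, up to a scalar, by substituting in each other position $l$ an element of $X_{i_l}$ on which $\psi_l$ does not vanish. By the two preceding paragraphs on $\Phi_i$ and $\beta$, neither kind of rejection can occur when (ii) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANSW} R.~Ait El Manssour, M.~Naraghi, M.~Shirmohammadi, and J.~Worrell, \emph{Algebraic closure of matrix sets recognized by 1-VASS}, arXiv preprint, 2025.

\bibitem{BW} T.~Becker and V.~Weispfenning, \emph{Gr\"obner bases}, Graduate Texts in Mathematics 141, Springer, 1993.

\bibitem{BS1} J.~Bell and D.~Smertnig, \emph{Noncommutative rational P\'olya series}, Selecta Math. (N.S.) \textbf{27} (2021), article 34.

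\bibitem{BS2} J.~Bell and D.~Smertnig, \emph{Computing the linear hull: deciding Deterministic? and Unambiguous? for weighted automata over fields}, Proceedings of LICS 2023.

\bibitem{BR} J.~Berstel and C.~Reutenauer, \emph{Recognizable formal power series on trees}, Theoret. Comput. Sci. \textbf{18} (1982), 115--148.

\bibitem{Bor} B.~Borchardt, \emph{The Myhill--Nerode theorem for recognizable tree series}, Developments in Language Theory, Lecture Notes in Comput. Sci. 2710, Springer, 2003, 146--158.

\bibitem{Bo} A.~Borel, \emph{Linear algebraic groups}, second edition, Graduate Texts in Mathematics 126, Springer, 1991.

\bibitem{CR} C.~W. Curtis and I.~Reiner, \emph{Representation theory of finite groups and associative algebras}, Interscience, 1962.

\bibitem{DJK} H.~Derksen, E.~Jeandel, and P.~Koiran, \emph{Quantum automata and algebraic groups}, J. Symbolic Comput. \textbf{39} (2005), 357--371.

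\bibitem{Do} V.~Dotsenko, \emph{A Quillen adjunction between algebras and operads, Koszul duality, and the Lagrange inversion formula}, arXiv preprint, 2016.

\bibitem{EKL} J.~Esparza, S.~Kiefer, and M.~Luttenberger, \emph{Newtonian program analysis}, J. ACM \textbf{57} (2010), no.~6.

\bibitem{ESS} J.-H. Evertse, H.~P. Schlickewei, and W.~M. Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. (2) \textbf{155} (2002), 807--836.

\bibitem{HOPW} E.~Hrushovski, J.~Ouaknine, A.~Pouly, and J.~Worrell, \emph{On strongest algebraic program invariants}, J. ACM \textbf{70} (2023), no.~5.

\bibitem{Ja} G.~Jacob, \emph{Un th\'eor\`eme de factorisation des produits d'endomorphismes de $K^N$}, J. Algebra \textbf{63} (1980), 389--412.

\bibitem{Karr} M.~Karr, \emph{Affine relationships among variables of a program}, Acta Inform. \textbf{6} (1976), 133--151.

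\bibitem{MZ} R.~McNaughton and Y.~Zalcstein, \emph{The Burnside problem for semigroups}, J. Algebra \textbf{34} (1975), 292--299.

\bibitem{MOS} M.~M\"uller-Olm and H.~Seidl, \emph{Precise interprocedural analysis through linear algebra}, Proceedings of POPL 2004, 330--341.

\bibitem{Ok} J.~Okni\'nski, \emph{Semigroups of matrices}, World Scientific, 1998.

\bibitem{Re} C.~Reutenauer, \emph{An Ogden-like iteration lemma for rational power series}, Acta Inform. \textbf{13} (1980), 189--197.

\bibitem{SMFK} H.~Seki, T.~Matsumura, M.~Fujii, and T.~Kasami, \emph{On multiple context-free grammars}, Theoret. Comput. Sci. \textbf{88} (1991), 191--229.

\end{thebibliography}

\end{document}
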